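# A linear bound for Burr's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every digraph with chromatic number at least $Ck$ contains every oriented tree on $k$ vertices, where $C$ is an absolute constant. This confirms a conjecture of Burr from 1980 up to a constant factor, and improves the bound $O(k\log k)$ of Fan, Lu and Chen.

## 1 Introduction

A recurring theme in Ramsey theory is that a graph which cannot be split into few simple pieces must contain prescribed subgraphs. For instance, a graph of chromatic number $k$ has a subgraph of minimum degree at least $k-1$, and so contains every tree on $k$ vertices. In this paper we study the corresponding question for digraphs. The *chromatic number* $\chi(D)$ of a digraph $D$ is that of its underlying graph, and an *oriented tree* is a tree in which every edge has been given a direction. There are graphs of large girth and large chromatic number, so oriented forests are the only digraphs that large chromatic number can force.

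Directed paths are well understood. By the Gallai–Hasse–Roy–Vitaver theorem, every digraph with chromatic number at least $k$ contains a directed path on $k$ vertices. It follows at once that every 2-edge-coloured tournament on $(k-1)^2+1$ vertices contains a monochromatic one. Bucić, Letzter and Sudakov [7] showed that, in this Ramsey problem, all oriented trees obey the same bound up to a constant factor. Bucić, Heberle, Letzter and Sudakov [6] showed that the bound for paths also extends to trees in random tournaments. Both proofs need arguments particular to the host graph, since no comparable version of the Gallai–Hasse–Roy–Vitaver theorem was available for trees.

Such a version was conjectured by Burr [8] in 1980. Let $f(k)$ be the least integer such that every digraph with chromatic number at least $f(k)$ contains every oriented tree on $k$ vertices. Burr conjectured that $f(k)=2k-2$. A regular tournament on $2k-3$ vertices has no out-star on $k$ vertices, so this would be best possible. For tournaments the statement is Sumner's conjecture. There a linear bound was first obtained by Häggkvist and Thomason [12], and Kühn, Mycroft and Osthus [13] proved the exact bound for large $k$.

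For general digraphs, Burr proved that $f(k)\le (k-1)^2$. Addario-Berry, Havet, Linhares Sales, Reed and Thomassé [1] improved this by a factor of about two. Bessy, Gonçalves and Reinald [4] obtained $O(k^{3/2})$, and Fan, Lu and Chen [11] recently obtained $O(k\log k)$. The conjecture is known for acyclic hosts [1] and for antidirected trees (see [15] and the references in [11]). Naia [14] gave a bound that depends on the order of the host. Our main result determines the order of magnitude of $f(k)$.

**Theorem 1.1.** *There is a constant $C$ such that every digraph with chromatic number at least $Ck$ contains every oriented tree on $k$ vertices.*

The proof gives $f(k)\le 400k$ for large $k$. It does not give the conjectured constant 2.

The chromatic number of a union of graphs is at most the product of their chromatic numbers. Hence the Ramsey theorem of [7] extends from tournaments to arbitrary hosts.

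**Corollary 1.2.** *If $\chi(D)\ge (Ck)^r$, then in every $r$-edge-colouring of $D$ some colour contains every oriented tree on $k$ vertices.*

This is tight up to the value of $C$, since the transitive tournament on $(k-1)^r$ vertices has an $r$-edge-colouring with no monochromatic directed path on $k$ vertices.

We use several ideas from earlier work. Building the tree from batches of leaves and a few long paths is the strategy of [4]. Deleting independent sets from an acyclic set, and refilling it afterwards, combines ideas from [1], [4] and Chvátal and Lovász [9]. Separating long directed cycles from a remainder that has none appears in [2]. Finally, Lemma 3.2 extends the absorbing set theorem of [11], and its proof follows their combination of vertex weights, Brouwer's theorem and the local lemma.

### 1.1 Organisation of the paper

Section 2 outlines the proof and Section 3 collects our tools. In Section 4 we show how to attach a directed path to a tree. In Section 5 we extend this to arbitrary paths and deduce Theorem 1.1.

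Digraphs are finite and have no loops or parallel edges. The length of a path or cycle is its number of edges. For a vertex set $X$ we write $\chi(X)$ for the chromatic number of the subgraph it induces. Logarithms are in base 2, and we do not optimise constants. Since $f(k)$ is finite, we may assume throughout that $k$ is large. We put
$$m=\lceil 25\log k\rceil,\qquad \ell=\lceil\sqrt k\,\rceil .$$

## 2 Overview

Suppose that $T$ is obtained from a tree $T'$ by attaching a piece. We look for a set $Y$ of small chromatic number such that every copy of $T'$ in $D-Y$ extends to a copy of $T$, and we think of $\chi(Y)$ as the cost of the piece. A single leaf costs $O(\log k)$ by [11], where it is also shown that absorbing sets cannot be cheaper. However, $m$ leaves together cost only $O(m)$. So we may assume that $T$ consists of $O(\log k)$ paths, and the task is to attach a long path at a cost proportional to its length.

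### Directed paths

After setting aside the vertices outside a maximal family of long cycles, we reduce to a digraph of bounded out-degree. A fixed point argument then gives a set $Y$ in which a path can be grown greedily until it reaches a vertex that starts a long path in $Y$. The difficulty is that this long path may run into the vertices already used.

To separate the two, we mark a sparse random set of vertices and make the greedy steps through marked vertices only. We show that chromatic number $O(\ell)$ already forces a vertex that is very likely to reach $\ell$ consecutive unmarked vertices. A union bound finishes the argument when few vertices are reachable. When many are reachable, one of them leads onto a stretch of a long cycle that the tree has not used.

### General trees

**Step 1: finding a path.** We show that a digraph avoiding some oriented path of length $r$ is $2r$-colourable. This gives no control over where the path starts.

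**Step 2: paths that begin with a turn.** If the first two edges of a path have opposite directions, then an edge of either direction can be used to enter it. We exploit this to build $Y$ in 64 stages that share only 7 palettes.

**Step 3: recursion.** Every path is a directed path followed by one that begins with a turn. So the cost $M(n)$ of a path of length $n$ satisfies $M(n)\le 7M(n/64)+O(n)$, and the factor $\log k$ disappears.

## 3 Prerequisites

We use Brouwer's fixed point theorem, Chernoff's bounds and the symmetric local lemma, together with the following facts (see [3]).

- **(F1)** A digraph with maximum out-degree $d$ is $(2d+1)$-colourable.
- **(F2)** A digraph with no directed path of length $r$ is $r$-colourable.
- **(F3)** (Bondy [5]) A strongly connected digraph with no directed cycle of length greater than $r\ge1$ is $r$-colourable.
- **(F4)** Every acyclic digraph has a *kernel*: an independent set containing an out-neighbour of every vertex outside it.

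**Lemma 3.1.** *If $D$ has no directed cycle of length greater than $\ell$, then there is a set $Y$ with $\chi(Y)\le 2\ell$ such that every vertex outside $Y$ starts a directed path of length $\ell$ whose other vertices lie in $Y$.*

**Proof.** Order the strong components $S_1,S_2,\dots$ so that edges between components go from later to earlier ones. Define $R_i\subseteq Y_i\subseteq S_i$ in turn. Let $Y_i$ consist of the vertices of $S_i$ with no out-neighbour in $R_1\cup\dots\cup R_{i-1}$. Let $R_i$ consist of the vertices of $Y_i$ that start a directed path of length $\ell$ inside $Y_1\cup\dots\cup Y_i$. Put $Y=\bigcup Y_i$ and $R=\bigcup R_i$.

There are no edges between different sets $R_i$, so $\chi(R)\le\ell$ by (F3). Also $\chi(Y\setminus R)\le \ell$ by (F2). Every vertex outside $Y$ has an out-neighbour in $R$, which gives the required path. ∎

For the next lemma, suppose that for certain vertices $v$ and vertex sets $Z$ we have declared $v$ to be *good for* $Z$. We call this notion *local* if, whenever $v$ is good for $Z$, it is also good for every set containing all vertices of $Z$ that can be reached from $v$ in $D[Z\cup\{v\}]$. In particular, $v$ is then good for every superset of $Z$.

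**Lemma 3.2.** *Let $D$ have maximum out-degree at most $\Delta$, where $\Delta\ge2$, and let $h\ge 25\log\Delta$ be an integer. Given a local notion of goodness, there is a set $Y=X\cup Z_0\cup Z_1$ with the following properties.*

1. *$\chi(X)\le 41h$.*
2. *For $j=0,1$, no vertex of $Z_j$ is good for $Z_j$.*
3. *Every vertex outside $Y$ has at least $h$ out-neighbours in $X$.*
4. *Every vertex of $X$ has at least $h$ out-neighbours in $X$ or is good for $Y$.*

**Proof.** Let $\pi(v)$ be the sum of $(2\Delta)^{-|P|}$ over all directed walks $P$ ending at $v$, where $|P|\ge 0$ is the length of $P$. The sum converges, since there are at most $|V(D)|\Delta^r$ walks of length $r$. We have
$$\pi(v)=1+\frac1{2\Delta}\sum_{u\to v}\pi(u).$$
Let $V_i=\{v:(2\Delta)^i\le\pi(v)<(2\Delta)^{i+1}\}$ for $i\ge 0$. By the displayed identity, an edge from $V_i$ ends in some $V_{i'}$ with $i'\ge i-1$, and $D[V_i]$ has maximum in-degree less than $4\Delta^2$.

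We treat the two parities $j\in\{0,1\}$ of $i$ separately, ignoring edges between them. Within one parity, no edge goes from a layer to a layer of smaller index. We process the layers in decreasing order. Consider $V_i$, and let $X'$ and $Y'$ be the parts of $X$ and $Y$ already chosen in layers of the same parity.

Write $\langle t\rangle=\min\{1,\max\{0,t\}\}$. For $x\in[0,1]^{V_i}$ and $v\in V_i$ put
$$\lambda_v=\frac1h\Big(|N^+(v)\cap X'|+\sum_{u\in N^+(v)\cap V_i}x_u\Big),\qquad s_v=\max_S\ \min_{u\in S}\ \langle 4-\lambda_u\rangle .$$
The maximum is over the sets $S\subseteq V_i$ such that $v$ is good for $Y'\cup S$. An empty minimum is 1 and an empty maximum is 0. These quantities are continuous in $x$, so by Brouwer's theorem we can choose $x$ with
$$x_v=\min\big\{\langle 5-\lambda_v\rangle,\ \max\{s_v,\langle\lambda_v-2\rangle\}\big\}\qquad\text{for all }v\in V_i. \tag{1}$$

Put each $v\in V_i$ into a set $X_i$ with probability $x_v$, independently. The number $\xi_v$ of out-neighbours of $v$ in $X'\cup X_i$ has mean $\lambda_vh$. Say that $v$ *fails* if $\lambda_v\ge2$ and $\xi_v<h$, or if $\lambda_v\le5$ and $\xi_v>10h$. By Chernoff's bounds this has probability at most $2e^{-h/4}\le2\Delta^{-9}$. Each such event shares a variable with at most $4\Delta^3$ others, and $2e\Delta^{-9}(4\Delta^3+1)\le1$. By the local lemma there is an outcome of positive probability in which no vertex fails. Fix it, add $X_i$ to $X$, and add $\{v\in V_i\setminus X_i:\lambda_v<4\}$ to $Z_j$.

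We check the four properties. A vertex of $V_i$ outside $Y$ has $\lambda_v\ge4$, which gives property 3.

A vertex $v\in X_i$ has $x_v>0$, so $\lambda_v<5$ by (1). Hence the part of $X$ of each parity has maximum out-degree at most $10h$, and property 1 follows from (F1). Moreover, $\lambda_v>2$ or $s_v>0$. In the first case $\xi_v\ge h$. In the second, $v$ is good for $Y'\cup S$ for some $S$ on which $\lambda<4$, and such an $S$ lies in $Y$. This gives property 4.

Finally, every $v\in Z_j\cap V_i$ has $x_v<1$ and $\lambda_v<4$, so (1) gives $s_v<1$ and $\lambda_v<3$. If such a $v$ were good for $Z_j$, then by locality it would be good for $Y'\cup(Z_j\cap V_i)$. As $\lambda<3$ on $Z_j\cap V_i$, this would give $s_v=1$, a contradiction. ∎

We describe oriented paths by words over $\{+,-\}$. A *$+$-neighbour* is an out-neighbour and a *$-$-neighbour* is an in-neighbour. For $w=w_1\cdots w_r$, a *$w$-path from $v_0$* is a sequence of distinct vertices $v_0,\dots,v_r$ in which $v_i$ is a $w_i$-neighbour of $v_{i-1}$.

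**Definition 3.3.** Let $w$ be a word with $|w|\le k$. A set $Y\subseteq V(D)$ *serves $w$ at* a vertex $v\notin Y$ if, for every $W\subseteq V(D)\setminus(Y\cup\{v\})$ with $|W|\le k-|w|$, there is a $w$-path from $v$ in $D-W$. The set $Y$ *serves $w$* if it does so at every vertex outside $Y$. The *cost* $c(w)$ is the least number such that every digraph has a set $Y$ serving $w$ with $\chi(Y)\le c(w)$.

**Observation 3.4.** *Let $w=u_s\cdots u_1$ with $|w|\le k$, and let $D_1=D$. For $1\le i\le s$, suppose that $B_i$ serves the word $u_i$ in $D_i$, and that $D_{i+1}$ is an induced subgraph of $D_i-B_i$. Then $B_1\cup\dots\cup B_s$ serves $w$ at every vertex of $D_{s+1}$. In particular, $c(w)\le\sum_i c(u_i)$.*

**Proof.** Given $v$ and $W$, build the path one piece at a time, taking the piece for $u_i$ in $D_i$ for $i=s,\dots,1$. When this piece is due, the path built so far lies in $D_{i+1}$, so it avoids $B_i$. At most $k-|u_i|$ vertices must be avoided, and none of them lies in $B_i$. So the piece exists. ∎

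For an oriented tree $T$, let $f(T)$ be the least chromatic number that forces a copy of $T$.

**Lemma 3.5.** *We have $c(+)=c(-)\le41m$. Moreover, let $T$ be an oriented tree on at most $k$ vertices.*

1. *If $T$ is obtained from a tree $T'$ by attaching $m$ out-leaves, or $m$ in-leaves, then $f(T)\le f(T')+41m$.*
2. *If $T$ is obtained from a tree $T'$ by attaching a $w$-path at its first vertex, then $f(T)\le f(T')+c(w)$.*

**Proof.** Apply Lemma 3.2 to the subgraph of $D$ induced by the vertices of out-degree less than $k$. Take $\Delta=k$ and $h=m$, and declare every vertex good for every set. Then $Z_0=Z_1=\emptyset$. We obtain $X$ with $\chi(X)\le41m$ such that every vertex outside $X$ has at least $m$ out-neighbours in $X$ or has out-degree at least $k$.

Thus $X$ serves $+$, and $m$ out-leaves can be added greedily to any copy of $T'$ in $D-X$. Since $\chi(D-X)\ge\chi(D)-41m$, this proves the first statement and part 1, up to reversing all edges.

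For part 2, let $Y$ serve $w$ and find $T'$ in $D-Y$. Apply Definition 3.3 at the vertex of attachment, with $W$ the set of the other vertices of this copy. ∎

## 4 Directed paths

In this section we prove that a long directed path has linear cost.

**Theorem 4.1.** *Every digraph $D$ has a set $Y$ with $\chi(Y)\le300\ell$ and the following property. For all $v\notin Y$ and $W\subseteq V(D)\setminus(Y\cup\{v\})$ with $|W|\le k$, there is a directed path of length $\ell$ from $v$ in $D-W$.*

### 4.1 A layering

**Lemma 4.2.** *Every digraph has a partition into non-empty independent sets $K_1,\dots,K_q$ with the following property. Write $\tau(v)=t$ if $v\in K_t$. For every vertex $v$ and every $1\le t<\tau(v)$, there is a directed path of length one or two from $v$ to $K_t$ along which $\tau$ strictly decreases.*

Note that for $t=\tau(v)-1$ this path must be a single edge.

**Proof.** We maintain a set $A$, initially empty. In step $t$, go through the remaining vertices outside $A$ one by one, and add a vertex to $A$ if it currently has no out-neighbour in $A$. Call the resulting set $A_t$. Every vertex is a sink of $A$ when it is added, so $A_t$ is acyclic. Let $K_t$ be a kernel of $A_t$, and delete $K_t$ from $A$ and from the digraph. Repeat until no vertices remain.

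Let $\tau(v)>t$. If $v\in A_t$, then $v$ has an out-neighbour in $K_t$. Otherwise $v$ has an out-neighbour $b\in A_t$. The vertex $v$ cannot join $A$ until $b$ has been deleted, so $\tau(b)<\tau(v)$. Either $b\in K_t$, or $\tau(b)>t$ and $b$ has an out-neighbour in $K_t$. ∎

### 4.2 Resilient vertices

*Mark* every vertex independently with probability $p=k^{-0.4}$. A directed path is *clean* if it has at least $\ell$ vertices and its last $\ell$ vertices are unmarked. A vertex $v$ is *resilient in* a set $Z$ if, with probability at least $1-k^{-4}$, there is a clean path from $v$ whose other vertices lie in $Z$. This is a local notion in the sense of Lemma 3.2.

**Lemma 4.3.** *If $\chi(G)>101\ell$, then some vertex of $G$ is resilient in $V(G)$.*

**Proof.** Let $L=\lceil k^{0.39}\rceil$ and $J=2\lceil50\ell/L\rceil$, so that $JL\le101\ell$ and $J=O(k^{0.11})$. Take the partition from Lemma 4.2. Then $q>JL$. We show that any $v\in K_q$ is resilient.

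For every vertex $y$ and every $j\ge1$ with $jL<\tau(y)$, use Lemma 4.2 to fix a directed path $R_j(y)$ from $y$ as follows. The function $\tau$ strictly decreases along it, its last $L$ vertices lie in $K_{jL},K_{jL-1},\dots,K_{(j-1)L+1}$, and it has at most one further vertex besides $y$. Call the last $L$ vertices its *body*, and the further vertex, if there is one, its *link*.

We grow a path from $v$ in rounds $j=J,J-1,\dots,1$, revealing marks as we go. At the start of round $j$, the current end $y$ satisfies $\tau(y)>jL$. The round has two parts.

- If $y$ has only just become the end (as $v$ has in round $J$), reveal the marks of the links of $R_1(y),\dots,R_j(y)$.
- Reveal the marks of the vertices in the body of $R_j(y)$ that have not yet been revealed. If none of these is marked, the round *succeeds* and we append $R_j(y)$. Otherwise we leave the path unchanged.

Since $\tau$ strictly decreases, the result is a path.

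We claim that every marked vertex of this path, other than $v$, was first revealed as a link. The bodies examined before round $j$ lie in layers above $jL$. So they are disjoint from the body examined in round $j$. They also avoid the links revealed in round $j$, since for $j<J$ a new end has $\tau(y)=jL+1$ and its links lie in lower layers. Thus every link, and every marked vertex in the body of a successful round, was first revealed as a link. This proves the claim.

At most $J^2$ vertices are first revealed as links, and each is marked with conditional probability $p$. So the probability that at least 40 of them are marked is at most $(J^2p)^{40}=O(k^{-7})$. Each round fails with conditional probability at most $pL\le2k^{-0.01}$. So the probability that at least $J/2$ rounds fail is at most $2^J(pL)^{J/2}=o(k^{-4})$.

Hence, with probability at least $1-k^{-4}$, the path has at least $JL/2\ge50\ell$ vertices after $v$, and fewer than 40 of them are marked. It then has $\ell$ consecutive unmarked vertices, so an initial segment is clean. ∎

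### 4.3 Proof of Theorem 4.1

Take a maximal family of disjoint directed cycles of length greater than $\ell$, and let $U$ be the set of their vertices. Apply Lemma 3.1 to $D-U$ to obtain a set $Y_0$.

Let $U'$ be the set of vertices of $U$ with at most $k^3$ out-neighbours in $U$. Apply Lemma 3.2 to $D[U']$ with $\Delta=k^3$ and $h=2\ell$, where good means resilient. This gives a set $Y_1=X\cup Z_0\cup Z_1$. By Lemma 4.3 we have $\chi(Z_0),\chi(Z_1)\le101\ell$. So $Y=Y_0\cup Y_1$ satisfies
$$\chi(Y)\le2\ell+82\ell+202\ell\le300\ell .$$

Let $v$ and $W$ be as in the theorem. If $v\notin U$, then Lemma 3.1 gives the path, so assume that $v\in U$. Let $B$ be the set of vertices of $U\setminus\{v\}$ that can be reached from $v$ by a directed path whose internal vertices lie in $Y_1$.

**Case 1: $|B|>k^3$.** The *stretch* of a vertex $x\in U$ consists of $x$ and the next $\ell^2$ vertices on its cycle. If the cycle has at most $\ell^2$ vertices, the stretch is the whole cycle. Every vertex lies in at most $\ell^2+1$ stretches, and $k(\ell^2+1)<k^3$. So some $x\in B$ has a stretch disjoint from $W$.

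Let $P$ be a directed path from $v$ to $x$ with internal vertices in $Y_1$. It avoids $W$, so we may assume that it has at most $\ell$ vertices. If the stretch is the whole cycle, follow $P$ to its first vertex on the cycle and then follow the cycle for $\ell$ steps. Otherwise the stretch is a path on $\ell^2+1$ vertices which begins on $P$ and has at most $\ell$ vertices on $P$. Hence some vertex $y$ of $P$ is followed in the stretch by $\ell$ vertices outside $P$. Follow $P$ to $y$ and continue along these vertices.

**Case 2: $|B|\le k^3$.** Then $v\in U'\setminus Y_1$. We shall find the path inside $Y_1\cup\{v\}$, which is disjoint from $W$. Put $X^*=X\cap B$. By Lemma 3.2, $v$ has at least $2\ell$ out-neighbours in $X^*$, and so does every vertex of $X^*$ that is not resilient in $Y_1$.

Form a list that begins with the vertices of $X^*$ that are resilient in $Y_1$. As long as possible, append a vertex of $X^*$ that has at least $\ell$ out-neighbours already in the list.

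Suppose first that the set $X'$ of unlisted vertices of $X^*$ is non-empty. Each of its vertices has more than $\ell$ out-neighbours in $X'$. Follow a path from $v$ through $Y_1$ until it first meets $X'$, and then take $\ell$ greedy steps inside $X'$.

So assume that all of $X^*$ is listed. Since
$$(k^3+1)(1-p)^\ell+k^3\cdot k^{-4}<1,$$
there is a marking with the following properties.

- The vertex $v$ has a marked out-neighbour in $X^*$.
- Every appended vertex has a marked out-neighbour earlier in the list.
- Every resilient vertex of $X^*$ starts a clean path in $Y_1$.

By the first two properties, there is a directed path from $v$ through marked vertices to a resilient vertex $u\in X^*$. Let $Q$ be a clean path from $u$ in $Y_1$, and let $I$ be the subpath formed by its last $\ell$ vertices. The path from $v$ to $u$ avoids $I$, because $v\notin Y_1$ and its other vertices are marked. Continuing along $Q$ gives a directed walk from $v$ to the first vertex of $I$ which avoids the rest of $I$. Shorten this walk to a path and append the rest of $I$. The result is a directed path from $v$ of length at least $\ell$. ∎

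## 5 General trees

### 5.1 Finding an oriented path

We first find oriented paths without prescribing their first vertex. The proof uses two copies of the procedure from Lemma 4.2, one for each direction.

**Lemma 5.1.** *Let $w$ be a word of length $r\ge1$. If $D$ contains no $w$-path, then $\chi(D)\le2r$.*

**Proof.** Write $w=\sigma_r\cdots\sigma_1$ and put $\sigma_{r+1}=\sigma_r$. We delete vertices gradually, keeping the remaining ones partitioned into two *pools* $A^+,A^-$ and two *queues* $Q^+,Q^-$. Initially all vertices are in $Q^{\sigma_1}$. We use two operations.

- To *fill* $A^\sigma$, go through $Q^\sigma$ one vertex at a time, and move a vertex to $A^\sigma$ if it currently has no $\sigma$-neighbour in $A^\sigma$. This keeps $A^\sigma$ acyclic. Afterwards every vertex of $Q^\sigma$ has a $\sigma$-neighbour in $A^\sigma$.
- To *drain $A^\sigma$ at time $t$*, record its current contents as $A^\sigma_t$. Then delete an independent set $K^\sigma_t\subseteq A^\sigma_t$ that contains a $\sigma_t$-neighbour of every other vertex of $A^\sigma_t$. Such a set exists by (F4), applied after reversing the edges if necessary.

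Split $\{1,\dots,r+1\}$ into maximal intervals on which $\sigma_t$ is constant, and treat them in increasing order. For an interval $[a,b]$ with sign $\sigma$, do the following.

1. Drain $A^{-\sigma}$ at times $a,\dots,b$.
2. Move to $Q^\sigma$ every vertex of $Q^{-\sigma}$ that has no $(-\sigma)$-neighbour left in $A^{-\sigma}$.
3. For $t=a,\dots,b$, fill $A^\sigma$ and then drain it at time $t$.

Write $A_t=A_t^+\cup A_t^-$.

**Claim.** *For $1\le t\le r$, every $v\in A_{t+1}$ has a $\sigma_t$-neighbour in $A_t$ that is deleted while $v$ is still present.*

If $v$ was already in its pool at time $t$, this follows from the definition of draining. Otherwise $v$ entered $A^\sigma$ in the filling for time $t+1$, where $t+1$ lies in an interval $[a,b]$ with sign $\sigma$.

Suppose that $t\ge a$, so that $\sigma_t=\sigma$. After the filling for time $t$, the vertex $v$ was in $Q^\sigma$ and had a $\sigma$-neighbour in $A^\sigma_t$. This neighbour must have been deleted before $v$ entered.

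Now suppose that $t=a-1$, so that $\sigma_t=-\sigma$. By step 2 for the previous interval, every vertex that was in $Q^\sigma$ at the end of that interval still has a $\sigma$-neighbour in $A^\sigma$. Such a vertex cannot enter at time $a$. So $v$ came from $Q^{-\sigma}$ in step 2 for the present interval. After the filling for time $t$ it had a $(-\sigma)$-neighbour in $A_t^{-\sigma}$, and this neighbour was deleted before $v$ was moved. This proves the claim.

If $A_{r+1}$ were non-empty, the claim would give vertices $v_{r+1},\dots,v_1$ with $v_t\in A_t$, where $v_t$ is a $\sigma_t$-neighbour of $v_{t+1}$ and is deleted strictly before it. These vertices are distinct, so they would form a $w$-path. Hence $A_{r+1}$ is empty. Any vertex left in a queue at the end has a neighbour in $A_{r+1}$, so the queues are empty too. Thus the $2r$ independent sets $K^+_t,K^-_t$ with $t\le r$ cover $D$. ∎

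### 5.2 Paths that begin with a turn

**Lemma 5.2.** *Let $w$ be a word with $|w|\le k$ whose first two letters differ. Write $w=u_{64}\cdots u_1$, where the words $u_i$ may be empty. Then*
$$c(w)\le 7\Big(4|w|+\max_i c(u_i)\Big)+41m .$$

**Proof.** Write $w=\sigma w'$ and $w'=(-\sigma)w''$. Let $D_1=D$. For $i=1,\dots,64$, choose a set $B_i$ that serves $u_i$ in $D_i$ with $\chi(B_i)\le c(u_i)$, and put $L_i=B_1\cup\dots\cup B_i$. A vertex of $L_i$ is *finished at stage $i$* if it starts both a $w'$-path and a $w''$-path in $D[L_i]$. Obtain $D_{i+1}$ from $D_i-B_i$ by deleting all in- and out-neighbours of finished vertices. Put $L=L_{64}$.

We first bound $\chi(L)$. To each $x\in L$ assign the interval $I(x)=[\alpha,\omega]$, where $x\in B_\alpha$ and $\omega$ is the first stage at which $x$ is finished. Put $\omega=65$ if there is no such stage. No neighbour of a finished vertex is added at a later stage, so adjacent vertices have intersecting intervals.

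If $i\in I(x)$, then either $x\in B_i$, or $x$ lies in $L_{i-1}$ and is not finished at stage $i-1$. The vertices of the second kind split into a set with no $w'$-path and a set with no $w''$-path. By Lemma 5.1,
$$\chi(\{x\in L:i\in I(x)\})\le 4|w|+\max_j c(u_j)\qquad\text{for }1\le i\le65. \tag{2}$$

Label $x$ with the unique integer in $I(x)$ that is divisible by the highest power of 2. Suppose that two vertices have different labels with the same 2-adic valuation. Between these labels there is an integer of higher valuation, which lies in neither interval. So the two intervals are disjoint and the vertices are not adjacent. Only 7 valuations occur, so $\chi(L)$ is at most 7 times the right-hand side of (2).

Now consider a vertex $v\notin L$. If $v$ is in $D_{65}$, then $L$ serves $w$ at $v$ by Observation 3.4. Otherwise $v$ has a finished neighbour $x$. If $x$ is a $\sigma$-neighbour of $v$, then $v$ starts a $w$-path whose other vertices lie in $L$, so again $L$ serves $w$ at $v$.

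Let $A$ be the set of the remaining vertices outside $L$. Each of them has a finished $(-\sigma)$-neighbour, and hence starts a $w'$-path whose other vertices lie in $L$. By Lemma 3.5 there is a set $B$ with $\chi(B)\le41m$ that serves the single letter $\sigma$ in $D[A]$. From a vertex of $A\setminus B$ we can step to a $\sigma$-neighbour in $A$, avoiding any given set $W$ as in Definition 3.3, and then follow a $w'$-path in $L$. Therefore $L\cup B$ serves $w$. ∎

### 5.3 Proof of Theorem 1.1

For $n\le k$, let $M(n)$ be the largest cost of a word of length at most $n$. We claim that whenever $n=64^j\ell\le k$,
$$M(n)\le370n+7^j\cdot41m\ell . \tag{3}$$

For $j=0$ this follows from Observation 3.4 and Lemma 3.5, by splitting the word into single letters.

Let $j\ge1$ and $|w|\le n$. Write $w=w^0w^1$, where all letters of $w^0$ are equal, and $w^1$ is empty or begins with two different letters. Split $w^0$ into at most $n/\ell$ words of length at most $\ell$. Theorem 4.1, applied after reversing the edges if necessary, gives $c(w^0)\le300n$. Split $w^1$ into 64 words of length at most $n/64$ and apply Lemma 5.2. This gives
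$$M(n)\le300n+7\big(4n+M(n/64)\big)+41m\le7M(n/64)+329n .$$
Since $7\cdot370/64+329<370$, the bound (3) follows by induction.

Now fix $n=64^j\ell$ with $k^{3/4}\le n<64k^{3/4}$. Then $7^j\ell\le\sqrt{n\ell}$, so the second term in (3) is $o(n)$ and $M(n)\le371n$. By Observation 3.4, every word $w$ of length at most $k$ satisfies
$$c(w)\le371(|w|+n). \tag{4}$$

Let $T$ be an oriented tree on $k$ vertices. As long as the current tree has at least $2m$ leaves, delete $m$ out-leaves or $m$ in-leaves. Suppose that $d$ vertices are deleted in total. The remaining tree has fewer than $2m$ leaves. So it can be built from a single vertex by attaching fewer than $2m$ paths, of total length less than $k-d$. By Lemma 3.5 and (4),
$$f(T)\le41d+1+371(k-d)+2m\cdot371n\le400k,$$
where we used $mn=O(k^{3/4}\log k)$. This proves Theorem 1.1. ∎

## 6 Concluding remarks and open problems

We have shown that $f(k)=\Theta(k)$. Burr's exact conjecture remains open, and the natural next question is whether $f(k)=(2+o(1))k$. Our reduction to trees with few leaves suggests where to look. Lemma 5.1 already spends only two colours per edge, and most of our loss comes from prescribing the first vertex of a path, in Theorem 4.1 and Lemma 5.2.

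For trees with few leaves even less should be needed. Dross and Havet [10] conjectured that chromatic number $k+t-1$ forces every oriented tree with $k$ vertices and $t$ leaves. It would be interesting to prove a bound of the form $(1+o(1))k+O(t)$.

Finally, our use of Brouwer's theorem makes the proof non-constructive. Is there a polynomial time algorithm which, given a digraph $D$ and an oriented tree $T$ on $k$ vertices, finds either a copy of $T$ in $D$ or a proper colouring of $D$ with $O(k)$ colours?
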